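# HALPHEN'S BOUND IN EVERY DIMENSION

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma\subset\mathbf P^r$ be an integral curve of degree $d=s_1$ and geometric genus $g$, lying on no $k$-dimensional variety of degree $<s_k$, for $k=2,\dots,r-1$. We prove that
$$2g-2\le d\Big(\frac{s_1}{s_2}+\dots+\frac{s_{r-2}}{s_{r-1}}+s_{r-1}-r-1\Big),$$
with no restriction on $r$ or on the numbers $s_k$. All smooth complete intersections attain the bound. It follows from an inequality valid for curves on any projective manifold. As an application, we obtain asymptotically sharp lower bounds for the degree of a linear series on a curve of high genus in $\mathbf P^r$.

## 0. Introduction.

Let $\Gamma$ be an integral complex curve of degree $d$ and geometric genus $g$ in $\mathbf P^3$. If $\Gamma$ lies on no surface of degree $<s$, then the theorem of Halphen [Ha], proved by Gruson and Peskine [GP], gives
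$$2g-2\le d\Big(\frac ds+s-4\Big).$$
Thus complete intersections have the largest possible genus.

In $\mathbf P^r$ one has to consider the varieties of all dimensions through the curve. Following Chiantini, Ciliberto and Di Gennaro, one says that $\Gamma$ satisfies the *flag condition* $(s_1,\dots,s_{r-1})$ if it has degree $s_1$ and lies on no $k$-dimensional variety of degree $<s_k$. The problem is to decide whether complete intersections are still extremal, that is, whether
$$2g-2\le d\Big(\frac{s_1}{s_2}+\dots+\frac{s_{r-2}}{s_{r-1}}+s_{r-1}-r-1\Big).\tag{H}$$

For $r\ge4$, the earlier results in this direction need numerical restrictions. A condition on surfaces alone is treated in [EH] and [CCD1], for $d\gg s_2$. For $r=4$, a sharp bound is proved in [CCD3] when $s_2>s_3^2-s_3$ and $d>\max\{12(s_2+1)^2,s_2^3\}$; see also [D2]. For arbitrary $r$, [CCD2] gives (H) up to error terms when $s_1\gg s_2\gg\dots\gg s_{r-1}$; see also [D1]. The lack of a Halphen bound for $r\ge5$ is pointed out by Di Gennaro and Franco in [DF]. For curves on threefolds, genus bounds have recently been derived from Bogomolov–Gieseker inequalities [LLPZ].

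Here we prove (H) for all $r$ and all $s_1,\dots,s_{r-1}$ (theorem 4.2). In fact the ambient space can be any projective manifold $X$, of any dimension $n$. Suppose that for each $k$-dimensional subvariety $Y\supset\Gamma$ there is an ample divisor $L$ with $(L\cdot\Gamma)^k\le w_2\cdots w_k\,(L^k\cdot Y)$. Our main result (theorem 4.1) is that
$$2g-2\le K_X\cdot\Gamma+w_2+\dots+w_n .$$
For a smooth curve this bounds the degree of the normal bundle, and for $n=2$ it is the Hodge index inequality. Both bounds also hold for the arithmetic genus when $\Gamma$ is Gorenstein.

The freedom in the choice of $X$ lets us treat curves with an extra linear series $g^N_\delta$, a problem which goes back to Accola [A]. Chiantini and Ciliberto [CC] proposed a Halphen theory for such curves. They found sharp bounds for $\delta$ for primary series on space curves, and partial results in $\mathbf P^r$; for complete intersections see [CL] and [L1]. We show that, for any $r$, if the genus is close to the bound (H), then every linear series of low degree is cut out by hypersurfaces of low degree (theorem 5.1). This gives asymptotically sharp bounds for $\delta$, whether or not the series is primary (corollary 5.2).

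The classical method estimates the Hilbert function of a hyperplane section. Instead, we construct a divisor having $\Gamma$ as a log canonical centre, and we apply adjunction. The centre is cut down through a chain of subvarieties, as in the work of Angehrn–Siu, Kawamata and Helmke [AS], [K1], [He]. At each step we keep track of the divisors of *all* bases of a space of sections. Such divisors come from K-stability [FO], [BJ], as does the use of bases adapted to two filtrations [AZ]. The recent proof of Fujita's freeness conjecture [O] also optimizes over all bases, and it uses semicontinuity over a flag variety, as we do; none of its results is needed here. Our use of the summation formula was suggested by [XZ]. The main new ingredient is theorem 2.5, which carries a sharp estimate for a multiplier ideal along the whole chain, however singular its members are. It takes the place of the descent lemma of [CC].

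Notation and quoted results are in §1. The descent lemma is proved in §2, and the chain is constructed in §3. The bounds for the genus are in §4, and linear series are treated in §5.

## 1. Notation.

We work over $\mathbf C$, and varieties are integral. Throughout, $X$ is a smooth projective variety of dimension $n\ge2$, $\Gamma\subset X$ is an integral curve, and $\sigma:C\to\Gamma$ is its normalization, of genus $g$.

**Definition 1.1.** Let $R$ be the conductor divisor on $C$, so that $\mathcal O_C(-R)$ is the largest ideal of $\mathcal O_C$ contained in $\mathcal O_\Gamma$. Put
$$g^*=g+\tfrac12\deg R .$$

One has $g\le g^*\le p_a(\Gamma)$, and $g^*=p_a(\Gamma)$ when $\Gamma$ is Gorenstein.

A *valuation* is the order $v=\operatorname{ord}_E$ along a prime divisor $E$ on a smooth birational model $X'\to X$. Its *centre* is the image of $E$ in $X$, and its log discrepancy is $A(v)=1+\operatorname{ord}_EK_{X'/X}$. A *$\mathbf Q$-ideal* is a formal product $\mathfrak a=\prod\mathfrak a_i^{c_i}$ of non-zero ideal sheaves with rational exponents $c_i\ge0$. We put $v(\mathfrak a)=\sum c_iv(\mathfrak a_i)$. Effective $\mathbf Q$-divisors are regarded as $\mathbf Q$-ideals.

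**Definition 1.2.** The multiplier ideal $\mathcal J(\mathfrak a)$ consists, on an open set $U$, of the regular functions $h$ such that
$$v(h)+A(v)>v(\mathfrak a)$$
for all $v$ whose centre meets $U$. The ideal $\mathcal J^-(\mathfrak a)$ is defined in the same way, with $\ge$ in place of $>$.

An effective $\mathbf Q$-divisor $\Delta$ is *log canonical (lc) along $\Gamma$* if $v(\Delta)\le A(v)$ for all $v$ whose centre contains $\Gamma$. The centres of those $v$ for which equality holds are the *lc centres* of $\Delta$. Thus all our lc centres contain $\Gamma$.

Both ideals can be computed on one log resolution, and $\mathcal J^-(\mathfrak a)=\mathcal J(\mathfrak a^{1-\epsilon})$ for $0<\epsilon\ll1$. We use the following known results.

**Theorem 1.3.**

a) (Restriction, [L2, §9.5.A and 9.5.35].) *Let $U,T$ be smooth varieties. Let $\mathfrak a$ be a $\mathbf Q$-ideal on $U\times T$ whose factors are non-zero on every fibre $U_\tau$. Then $\mathcal J(\mathfrak a_\tau^c)\subset\mathcal J(\mathfrak a^c)\mathcal O_{U_\tau}$ for all $\tau\in T$ and $c>0$. For $\tau$ in a dense open set, equality holds for all $c$. Hence the same statements hold for $\mathcal J^-$.*

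b) (Summation, [T], [JM].) *For non-zero ideals on a smooth variety,*
$$\mathcal J((\mathfrak a+\mathfrak b)^c)=\sum_{\lambda+\mu=c,\ \lambda,\mu\ge0}\mathcal J(\mathfrak a^\lambda\mathfrak b^\mu).$$

c) ([K1, Proposition 1.5].) *A divisor which is lc along $\Gamma$ has finitely many lc centres. Any component through $\Gamma$ of the intersection of two of them is again an lc centre.*

d) (Kawamata–Viehweg vanishing, [L2, §9.1.C].) *Let $\mu$ be a projective morphism from a smooth variety $X'$, and let $N$ be an integral divisor on $X'$. Let $B$ be a simple normal crossing $\mathbf Q$-divisor with coefficients in $[0,1)$. If $N-K_{X'}-B$ is $\mu$-ample, then $R^i\mu_*\mathcal O(N)=0$ for $i>0$.*

Let $V\neq0$ be a space of sections of a line bundle on $X$. The *divisor of a basis* $\varphi_1,\dots,\varphi_h$ of $V$ is $\sum\operatorname{div}\varphi_i$. A basis is *adapted* to a filtration of $V$ if each step of the filtration is spanned by a part of the basis. By linear algebra, any two filtrations have a common adapted basis.

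A valuation $v$ filters $V$. We put $S(V,v)=\sum v(\varphi_i)$ for a basis adapted to $v$. This is the maximum of $\sum v(\varphi_i)$ over all bases.

**Definition 1.4.** A *system* $\mathcal V$ is a finite sequence of pairs $(V_l,t_l)$, where $V_l$ is a space of sections as above and $t_l\ge0$ is rational. Put
$$S(\mathcal V,v)=\sum t_lS(V_l,v).$$
A *basis* of $\mathcal V$ is a choice of a basis in each $V_l$. Its divisor is $\sum t_lD_l$, where $D_l$ is the divisor of the basis of $V_l$.

A *flag* $\mathcal F$ of $\mathcal V$ is a choice of a complete flag $V_l=F_{l,1}\supset F_{l,2}\supset\cdots$ of non-zero subspaces in each $V_l$. Writing $\operatorname{Bs}$ for the base ideal, we put
$$\mathfrak a_{\mathcal F}=\prod_{l,i}\operatorname{Bs}(F_{l,i})^{t_l}.$$

If $\Delta$ is the divisor of a basis adapted to $\mathcal F$, then $v(\Delta)\ge v(\mathfrak a_{\mathcal F})$ for every $v$.

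Until the end of §3 we fix positive rational *weights* $w_1,\dots,w_n$, with $w_1=1$, and we put $W=w_1+\dots+w_n$.

**Definition 1.5.** Let $Y\subset X$ be a subvariety of dimension $k\ge1$. A *frame* of $Y$ is a smooth point $y\in Y$ together with local coordinates $x_1,\dots,x_k$ of $Y$ at $y$. Give $x_i$ the weight $w_i$. For $h\in\mathcal O_{X,y}$, let $\xi(h)$ be the least weight of a monomial in the Taylor series of $h|_Y$. Let $\operatorname{ord}_\gamma(h)$ be the order of $h$ on the $x_1$-axis $\gamma\subset Y$. Both may be infinite, and both extend to $\mathbf Q$-ideals.

We denote by $\Sigma_k(h)$ the least possible total weight of $h$ distinct monomials in $x_1,\dots,x_k$.

**Remark 1.6.** Since $w_1=1$, we have $\operatorname{ord}_\gamma\ge\xi$.

Suppose that no non-zero element of $V$ vanishes on $Y$. Given a frame of $Y$, order the monomials by weight and then lexicographically. Then $V$ has a basis $\varphi_1,\dots,\varphi_h$ with strictly increasing initial monomials. The flag $F_i=\langle\varphi_i,\dots,\varphi_h\rangle$ satisfies
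$$\sum_i\xi(\operatorname{Bs}F_i)\ge\Sigma_k(\dim V).$$

## 2. Basic Results.

We first prove three properties of $\mathcal J^-$. The first two lead to the descent lemma. The third turns its conclusion into a bound for the genus.

**Proposition 2.1 (Semicontinuity).** *Let $U$ be a smooth variety and $T$ a variety. Let $\mathfrak a$ be a $\mathbf Q$-ideal on $U\times T$ whose factors are non-zero on every fibre. Let $\gamma:T\times\operatorname{Spec}\mathbf C[z]/(z^e)\to U$ be a morphism. Then the set*
$$T_0=\{\tau\in T:\ \gamma_\tau^*h=0\text{ for all }h\in\mathcal J^-(\mathfrak a_\tau)\}$$
*is closed.*

*Proof.* Replace $T$ by a resolution of a component of the closure of $T_0$. We may then assume that $T$ is smooth and $T_0$ is dense, and we must show that $T_0=T$.

Pull $\mathcal J^-(\mathfrak a)$ back to an ideal of the free $\mathcal O_T$-module $\mathcal O_T[z]/(z^e)$. By the generic equality in 1.3 a), its sections vanish over a dense subset of $T$. Hence they are zero. The inclusion in 1.3 a) now shows that every $\tau$ lies in $T_0$. ◇

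**Proposition 2.2 (Leading Term Lemma).** *Let $v$ be a valuation with centre $Y$. Let $\mathfrak a=\prod\mathfrak a_i^{c_i}$ be a $\mathbf Q$-ideal, defined near a point of $Y$, with $v(\mathfrak a)=A(v)$. Let $\mathfrak a_i'$ be ideals, possibly zero, with $v(\mathfrak a_i')>v(\mathfrak a_i)$. Then*
$$\mathcal J^-\Big(\prod(\mathfrak a_i+\mathfrak a_i')^{c_i}\Big)\subset\mathcal J^-(\mathfrak a)+\mathcal I_Y .$$

*Proof.* Clear denominators and expand the product. This writes $\mathfrak a$ as $\mathfrak A^c$ and the other product as $(\mathfrak A+\mathfrak A')^c$, where $\mathfrak A,\mathfrak A'$ are ideals and $v(\mathfrak A')\ge v(\mathfrak A)+1$. We may assume $\mathfrak A'\ne0$.

Fix $\epsilon_0>0$ with $\mathcal J(\mathfrak A^{c-\epsilon_0})=\mathcal J^-(\mathfrak a)$. For $0<\epsilon\ll\epsilon_0$, theorem 1.3 b) gives
$$\mathcal J^-((\mathfrak A+\mathfrak A')^c)=\sum_{\lambda+\mu=c-\epsilon}\mathcal J(\mathfrak A^\lambda\mathfrak A'^\mu).$$
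The terms with $\lambda\ge c-\epsilon_0$ lie in $\mathcal J^-(\mathfrak a)$. For the other terms we have $\mu>\epsilon_0-\epsilon$, so that
$$v(\mathfrak A^\lambda\mathfrak A'^\mu)\ge(c-\epsilon)v(\mathfrak A)+\mu\ge c\,v(\mathfrak A)=A(v).$$
Any element $h$ of such a term has $v(h)>0$, and so lies in $\mathcal I_Y$. ◇

The next statement is a form of Kawamata's subadjunction [K2]. For curves it has a short direct proof.

**Proposition 2.3 (Adjunction Lemma).** *Let $\Delta$ be lc along $\Gamma$, with $\Gamma$ as an lc centre. Then, for every smooth point $z$ of $\Gamma$,*
$$2g^*-2+\operatorname{ord}_z\big(\mathcal J^-(\Delta)\mathcal O_\Gamma\big)\le(K_X+\Delta)\cdot\Gamma .$$

*Proof.* Choose an effective ample divisor $M$ which contains $\Gamma$ but no other lc centre. Take a log resolution $\mu:X'\to X$ of $\Delta+M$ and write
$$\mu^*(K_X+\Delta)=K_{X'}+\sum b_iE_i ,$$
where the $E_i$ are the exceptional divisors and the components of $\mu^*(\Delta+M)$. Call $E_i$ *relevant* if $\mu(E_i)\supset\Gamma$. For relevant divisors $b_i\le1$. We may assume that $b_i=1$ for some $E_i$ with $\mu(E_i)=\Gamma$.

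Choose a small general effective $\mathbf Q$-divisor $F$, supported on $\bigcup E_i$, with $\mu^*M-F$ ample. Among the relevant $E_i$ with $b_i=1$, consider the ratio
$$\operatorname{ord}_{E_i}(\mu^*M+F)\,/\operatorname{ord}_{E_i}(\Delta).$$
Since $F$ is general, its maximum $1/\lambda$ is attained by a single divisor $E$. Since $F$ is small, $\operatorname{ord}_EM>0$. Hence $\mu(E)=\Gamma$, and $\mu|_E$ factors through a map $\phi:E\to C$.

For a small rational $\epsilon>0$, define $B$ by
$$E+B=\sum b_iE_i+\epsilon\big(\lambda(\mu^*M+F)-\mu^*\Delta\big).$$
Then $E$ does not occur in $B$, and the relevant divisors have coefficient $<1$ in $B$. Put $N=-\lfloor B\rfloor$ and $\Theta=K_X+(1-\epsilon)\Delta+2\epsilon\lambda M$. We have
$$N-E\equiv K_{X'}+\{B\}+\epsilon\lambda(\mu^*M-F)-\mu^*\Theta.\tag{1}$$

The positive part of $N$ is exceptional, so $\mathcal I=\mu_*\mathcal O(N)$ is an ideal sheaf. It is trivial at the general point of $\Gamma$. For small $\epsilon$ we have $\lfloor B\rfloor\ge\sum(\lceil b_i\rceil-1)E_i$, so $\mathcal I\subset\mathcal J^-(\Delta)$.

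By (1) and 1.3 d), the map $\mathcal I\to\mu_*\mathcal O_E(N)$ is surjective. Its kernel is $\mathcal I\cap\mathcal I_\Gamma$. Thus $\mathcal I\mathcal O_\Gamma=\sigma_*\phi_*\mathcal O_E(N)$ is a non-zero ideal of $\mathcal O_\Gamma$ which is also an $\mathcal O_C$-module. It follows that
$$\phi_*\mathcal O_E(N)=\mathcal O_C(-Q),\qquad Q\ge R+\operatorname{ord}_z\big(\mathcal J^-(\Delta)\mathcal O_\Gamma\big)\,z .$$

Put $p=\lfloor(K_X+\Delta)\cdot\Gamma\rfloor+1$. For small $\epsilon$ we have $p>\Theta\cdot\Gamma$. Let $P$ be any divisor of degree $p$ on $C$. By (1), the divisor $N|_E+\phi^*P-K_E-\{B\}|_E$ is ample. Hence $H^1(E,N|_E+\phi^*P)=0$, and the Leray sequence gives $H^1\mathcal O_C(P-Q)=0$. So every divisor of degree $p-\deg Q$ on $C$ is non-special. This forces $p-\deg Q\ge2g-1$, and the claim follows. ◇

**Definition 2.4.** A *chain* consists of subvarieties
$$X=Y_0\supsetneq Y_1\supsetneq\dots\supsetneq Y_q=\Gamma,$$
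pairs $(V_j,t_j)$ for $0\le j<q$, and valuations $v_1,\dots,v_q$. Writing $\mathcal V_j$ for the system $(V_l,t_l)_{l<j}$, we require that:

(i) no non-zero element of $V_j$ vanishes on $Y_j$;

(ii) $v_j$ has centre $Y_j$, and $S(\mathcal V_j,v_j)=A(v_j)$.

We put $k_j=\dim Y_j$ and
$$\beta_j=\sum_{l<j}t_l\,\Sigma_{k_l}(\dim V_l)-W .$$

**Theorem 2.5 (Descent Lemma).** *In any chain, each $Y_j$ has a dense open subset $Y_j^\circ$ with the following property. Take a frame of $Y_j$ at a point $y\in Y_j^\circ$. Take a $\mathbf Q$-ideal $\mathfrak c$ on a neighbourhood of $y$ in $X$, none of whose factors vanishes on $Y_j$. Then there is a flag $\mathcal G$ of $\mathcal V_j$ such that*
$$\operatorname{ord}_\gamma\mathcal J^-(\mathfrak a_{\mathcal G}\,\mathfrak c)\ge\xi(\mathfrak c)+\beta_j .$$
*For $j\ge1$, the flag $\mathcal G$ can be chosen to refine the filtrations defined by $v_j$.*

*Proof.* For $j=0$ the system is empty, and $\xi$ is a rational multiple of a valuation, with log discrepancy $W$. Hence every $h\in\mathcal J^-(\mathfrak c)$ satisfies $\operatorname{ord}_\gamma h\ge\xi(h)\ge\xi(\mathfrak c)-W$.

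Assume the statement for $j$. Write $Y=Y_j$ and $Y'=Y_{j+1}$, of dimensions $k>k'$, and put $v=v_{j+1}$. Take a resolution $\pi:\tilde Y\to Y$ and a subvariety $\tilde Y'\subset\tilde Y$ mapping generically finitely onto $Y'$. Let $Y_{j+1}^\circ$ be a dense open set of smooth points of $Y'$ over which $\tilde Y'\to Y'$ is étale.

Fix a frame $(y;x_1,\dots,x_{k'})$ of $Y'$ with $y\in Y^\circ_{j+1}$, and a $\mathbf Q$-ideal $\mathfrak c$ as in the statement. Put $\theta=\xi(\mathfrak c)$. Lift the $x_i$ to functions on an affine neighbourhood $U$ of $y$ in $X$. Choose an integer $p>0$ such that all $p/w_i$ are integers, and put
$$\mathfrak b=(x_1^{p/w_1},\dots,x_{k'}^{p/w_{k'}})\subset\mathcal O_U .$$

*Step 1. There is a flag $\mathcal F$ of $\mathcal V_{j+1}$ with*
$$\operatorname{ord}_\gamma\mathcal J^-(\mathfrak a_{\mathcal F}\,\mathfrak b^{\theta/p})\ge\theta+\beta_{j+1}.\tag{2}$$

We may assume that $e=\lceil\theta+\beta_{j+1}\rceil$ is positive. Pick $\tilde y\in\tilde Y'$ over $y$. Let $x_{k'+1},\dots,x_k$ be local equations of $\tilde Y'$ in $\tilde Y$ at $\tilde y$. Then $x=(x_1,\dots,x_k)$ is an étale map to $\mathbf A^k$ on an open neighbourhood $T\subset\pi^{-1}(U)$ of $\tilde y$.

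For $\tau\in T$, the formal arc $z\mapsto x(\tau)+(z,0,\dots,0)$ lifts uniquely to an arc in $T$ through $\tau$. Let $\gamma_\tau$ be its image in $U$. Modulo $z^e$ these arcs form an algebraic family, because $x$ is étale. The lifted arc through $\tilde y$ lies in $\tilde Y'$, so $\gamma_{\tilde y}=\gamma$. Put
$$\mathfrak b_\tau=\big((x_i-x_i(\tau))^{p/w_i}:\ i\le k'\big)\subset\mathcal O_U,$$
so that $\mathfrak b_{\tilde y}=\mathfrak b$.

For general $\tau$, the map $\pi$ is an isomorphism near $\tau$ and $\pi(\tau)\in Y_j^\circ$. The functions $x_i-x_i(\tau)$, $i\le k$, then give a frame of $Y$ with axis $\gamma_\tau$. Its weighted order $\xi_\tau$ satisfies $\xi_\tau(\mathfrak b_\tau)=p$. Let $(F_i)$ be the flag of $V_j$ given by remark 1.6 for this frame. Apply the inductive hypothesis to the $\mathbf Q$-ideal $\prod_i\operatorname{Bs}(F_i)^{t_j}\cdot\mathfrak b_\tau^{\theta/p}$. It gives a flag of $\mathcal V_j$ which, together with $(F_i)$, forms a flag $\mathcal F$ of $\mathcal V_{j+1}$ with
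$$\operatorname{ord}_{\gamma_\tau}\mathcal J^-(\mathfrak a_{\mathcal F}\,\mathfrak b_\tau^{\theta/p})\ge e .$$

The flags of $\mathcal V_{j+1}$ form a projective variety. By proposition 2.1, the pairs $(\tau,\mathcal F)$ satisfying the last inequality form a closed set. Its image in $T$ is closed and dense, so it contains $\tilde y$. This proves (2).

*Step 2. Passage from $\mathfrak b^{\theta/p}$ to $\mathfrak c$.*

Write $\mathfrak c=\prod\mathfrak c_\alpha^{c_\alpha}$. Let $\mathfrak m_\alpha\subset\mathcal O_U$ be generated by the monomials in $x_1,\dots,x_{k'}$ of weight $\ge\xi(\mathfrak c_\alpha)$. Near $y$ we have
$$\mathfrak c_\alpha\subset\mathfrak m_\alpha+\mathcal I_{Y'},\qquad v(\mathfrak m_\alpha)=0<v(\mathcal I_{Y'}).$$
Every valuation $u$ whose centre meets $U$ satisfies $u(x_i)\ge w_i\,u(\mathfrak b)/p$ for $i\le k'$. Therefore
$$u\Big(\prod\mathfrak m_\alpha^{c_\alpha}\Big)\ge u(\mathfrak b^{\theta/p}).\tag{3}$$

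Next we modify $\mathcal F$. In each $V_l$, $l\le j$, choose a basis $(\varphi_{l,i})$ adapted to both $\mathcal F$ and $v$, numbered so that $F_{l,i}=\langle\varphi_{l,h}:h\ge i\rangle$. Define two ideals:

- $\mathfrak a_{l,i}$ is generated by the $\varphi_{l,h}$ with $h\ge i$ and $v(\varphi_{l,h})=v(\varphi_{l,i})$;
- $\mathfrak a'_{l,i}$ is generated by the $\varphi_{l,h}$ with $v(\varphi_{l,h})>v(\varphi_{l,i})$.

Reorder each basis by increasing value of $v$, keeping the old order among elements of equal value. The resulting flag $\mathcal G$ refines the filtrations defined by $v$, and
$$\mathfrak a_{\mathcal G}=\prod(\mathfrak a_{l,i}+\mathfrak a'_{l,i})^{t_l}.$$
Moreover $\mathfrak a_{l,i}\subset\operatorname{Bs}(F_{l,i})$, and
$$v\Big(\prod\mathfrak a_{l,i}^{t_l}\prod\mathfrak m_\alpha^{c_\alpha}\Big)=S(\mathcal V_{j+1},v)=A(v).$$
Hence proposition 2.2 and (3) give, near $y$,
$$\begin{aligned}
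\mathcal J^-(\mathfrak a_{\mathcal G}\,\mathfrak c)&\subset\mathcal J^-\Big(\prod(\mathfrak a_{l,i}+\mathfrak a'_{l,i})^{t_l}\prod(\mathfrak m_\alpha+\mathcal I_{Y'})^{c_\alpha}\Big)\\
&\subset\mathcal J^-\Big(\prod\mathfrak a_{l,i}^{t_l}\prod\mathfrak m_\alpha^{c_\alpha}\Big)+\mathcal I_{Y'}\\
&\subset\mathcal J^-(\mathfrak a_{\mathcal F}\,\mathfrak b^{\theta/p})+\mathcal I_{Y'} .
\end{aligned}$$
Since $\gamma$ lies in $Y'$, the statement for $j+1$ follows from (2). ◇

## 3. Numerical results.

We now construct a chain for which $\beta_q$ is large compared with the degree of the divisors involved.

**Definition 3.1.** For a subvariety $Y\supset\Gamma$ of dimension $k\ge2$, put
$$\Pi(Y)=\inf_L\frac{(L\cdot\Gamma)^k}{L^k\cdot Y},$$
where $L$ runs over the ample divisors of $X$.

A space $V$ of sections of a line bundle on $X$ is *suited to $Y$* if:

(i) no non-zero element of $V$ vanishes on $Y$, but some non-zero element vanishes on $\Gamma$;

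(ii) there are a filtration of $V$ and an effective divisor $Z\not\supset\Gamma$ such that the divisor $D$ of every adapted basis satisfies
$$D\ge Z,\qquad(D-Z)\cdot\Gamma\le\Sigma_k(\dim V).$$

**Proposition 3.2.** *If $\Pi(Y)<w_1\cdots w_k$, then there is a space suited to $Y$.*

*Proof.* Choose a very ample $L$ with
$$L\cdot\Gamma<(w_1\cdots w_k\,L^k\cdot Y)^{1/k},\tag{4}$$
and a section $f$ of $L$ not vanishing on $\Gamma$. Let $h(i)$ be the rank of the restriction map $H^0(X,iL)\to H^0(Y,iL)$, and put $h(-1)=0$. Choose inductively subspaces $U_i\subset H^0(X,iL)$ which map isomorphically onto the image and satisfy $fU_{i-1}\subset U_i$.

For $m\gg0$ take $V=U_m$, filtered by the subspaces $f^{m-i}U_i$. We have $h(m)\sim m^k(L^k\cdot Y)/k!$ with $k\ge2$, so (i) holds.

In an adapted basis, exactly $h(i)-h(i-1)$ elements first appear in the step $f^{m-i}U_i$. Hence $D\ge Z$, where
$$Z=\sum_{i=0}^m(m-i)\big(h(i)-h(i-1)\big)\operatorname{div}f .$$
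Furthermore
$$(D-Z)\cdot\Gamma=(L\cdot\Gamma)\sum_{i=0}^m i\big(h(i)-h(i-1)\big)\sim\frac k{k+1}\,m\,h(m)\,(L\cdot\Gamma).$$

On the other hand, the number of monomials of weight $\le\lambda$ in $k$ variables is asymptotic to $\lambda^k/(k!\,w_1\cdots w_k)$. Their mean weight is asymptotic to $k\lambda/(k+1)$. Therefore
$$\Sigma_k(h(m))\sim\frac k{k+1}\,m\,h(m)\,(w_1\cdots w_k\,L^k\cdot Y)^{1/k}.$$
By (4), condition (ii) holds for $m\gg0$. ◇

**Theorem 3.3.** *Assume that $\Pi(Y)<w_1\cdots w_k$ for every $k\ge2$ and every $k$-dimensional subvariety $Y\supset\Gamma$. Then there is a chain in which each $V_j$ is suited to $Y_j$, and the divisor of every basis of $\mathcal V_q$ is lc along $\Gamma$.*

*Proof.* Start with $Y_0=X$ and the empty system. Suppose that $Y_j\supsetneq\Gamma$, the system $\mathcal V_j$ and, if $j\geq 1$, the valuation $v_j$ have been constructed. Suppose also that the divisors of all bases of $\mathcal V_j$ are lc along $\Gamma$. Choose $V_j$ suited to $Y_j$.

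Let $\Delta$ be the divisor of a basis of $\mathcal V_j$, and $D$ the divisor of a basis of $V_j$. Put
$$c(\Delta,D)=\sup\{t\ge0:\ \Delta+tD\text{ is lc along }\Gamma\}.$$
When finite, this number equals $(A(u)-u(\Delta))/u(D)$ for some divisor $u$ on a log resolution. The bases are parametrized by a variety, which has a finite stratification with a simultaneous log resolution over each stratum. Hence $c$ takes finitely many values, all rational or infinite. Some value is finite, because some element of $V_j$ vanishes on $\Gamma$. Let $t_j$ be the smallest value. Then the divisors of all bases of $\mathcal V_{j+1}$ are lc along $\Gamma$.

Take $\Delta,D$ attaining the minimum. There is a valuation $u$, with centre $Y''\supset\Gamma$, such that $u(D)>0$ and $u(\Delta+t_jD)=A(u)$. As $Y''$ lies in $D$, it does not contain $Y_j$.

Let $\Delta^*$ be the divisor of a basis of $\mathcal V_{j+1}$ adapted to $u$ and, if $j\ge1$, also to $v_j$. It is lc along $\Gamma$, and
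$$u(\Delta^*)\ge u(\Delta+t_jD)=A(u),\qquad v_j(\Delta^*)\ge S(\mathcal V_j,v_j)=A(v_j).$$
So $Y''$ is an lc centre of $\Delta^*$, and so is $Y_j$ if $j\ge1$.

Let $Y_{j+1}$ be a component of $Y_j\cap Y''$ containing $\Gamma$. It is strictly contained in $Y_j$, and it is an lc centre of $\Delta^*$ by 1.3 c). Choose $v_{j+1}$ with centre $Y_{j+1}$ and $v_{j+1}(\Delta^*)=A(v_{j+1})$. Since the divisors of all bases are lc along $\Gamma$, we get $S(\mathcal V_{j+1},v_{j+1})=A(v_{j+1})$.

The dimension drops at each step, so the process ends at $\Gamma$. ◇

## 4. Bounds for the genus.

**Theorem 4.1.** *Let $X$ be a smooth projective variety of dimension $n\geq 2$, and let $\Gamma\subset X$ be an integral curve. Let $w_2,\dots,w_n$ be positive real numbers such that*
$$\Pi(Y)\le w_2\cdots w_k$$
*for every $k=2,\dots,n$ and every $k$-dimensional subvariety $Y\supset\Gamma$. Then*
$$2g-2\le2g^*-2\le K_X\cdot\Gamma+w_2+\dots+w_n .$$

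*Proof.* By increasing the $w_i$ slightly, we may assume that they are rational and that the hypotheses are strict inequalities. Put $w_1=1$ and take the chain of theorem 3.3. Let $Z_j$ be the divisor attached to $V_j$ in definition 3.1. Put $Z=\sum t_jZ_j$ and $\beta=\beta_q$. Fix a smooth point $z\in Y_q^\circ\subset\Gamma$ outside $Z$. For a frame of $\Gamma$ at $z$, both $\xi$ and $\operatorname{ord}_\gamma$ are the order of vanishing on $\Gamma$ at $z$.

Fix a rational $\epsilon\in(0,1)$. Choose a rational $\theta>0$ such that $\theta+\beta-\epsilon$ is an integer. There is an effective $\mathbf Q$-divisor $M\not\supset\Gamma$ with
$$\operatorname{ord}_z(M|_\Gamma)=\theta,\qquad M\cdot\Gamma\le\theta+\epsilon .$$
Indeed, let $L$ be ample and $m\gg0$. By Riemann–Roch, some member of $|mL|$ not containing $\Gamma$ meets it at $z$ with multiplicity at least $mL\cdot\Gamma-p_a(\Gamma)$. A rational multiple of this member will do.

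Apply the descent lemma with $j=q$ and $\mathfrak c=M$. We get a flag $\mathcal G$ of $\mathcal V_q$ refining the filtrations defined by $v_q$. Choose a basis of $\mathcal V_q$ adapted both to $\mathcal G$ and to the filtrations of definition 3.1. Its divisor $\Delta$ has three properties.

(i) $\Delta$ is lc along $\Gamma$, and $v_q(\Delta)=S(\mathcal V_q,v_q)=A(v_q)$. So $\Gamma$ is an lc centre.

(ii) $\Delta\ge Z$, and $(\Delta-Z)\cdot\Gamma\le\sum t_j\Sigma_{k_j}(\dim V_j)=\beta+W$.

(iii) The order of $\mathcal J^-(\Delta+M)\mathcal O_\Gamma$ at $z$ is at least $\theta+\beta$. Being an integer, it is at least $\theta+\beta-\epsilon+1$.

The effective divisor $\Delta-Z+M$ coincides with $\Delta$ at the general point of $\Gamma$, and with $\Delta+M$ near $z$. Proposition 2.3, applied to it, gives
$$2g^*-2+(\theta+\beta-\epsilon+1)\le K_X\cdot\Gamma+(\beta+W)+(\theta+\epsilon).$$
That is, $2g^*-2\le K_X\cdot\Gamma+W-1+2\epsilon$. Let $\epsilon$ tend to $0$. ◇

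**Theorem 4.2.** *Let $\Gamma\subset\mathbf P^r$ be an integral curve of degree $d$. Let $s_1=d,s_2,\dots,s_{r-1},s_r=1$ be positive real numbers. Assume that, for each $k$, the curve lies on no $k$-dimensional variety of degree $<s_k$. Then*
$$2g-2\le2g^*-2\le d\Big(\sum_{k=1}^{r-1}\frac{s_k}{s_{k+1}}-r-1\Big).$$

*Proof.* Put $w_k=d\,s_{k-1}/s_k$. If $Y\supset\Gamma$ has dimension $k$, then
$$\Pi(Y)=d^k/\deg Y\le d^k/s_k=w_2\cdots w_k .$$
Apply theorem 4.1. ◇

Both theorems are sharp, for every multidegree.

**Proposition 4.3.** *Embed $X$ in a projective space. Suppose that the integral curve $\Gamma$, of degree $d$, is the complete intersection of $X$ with hypersurfaces of degrees $a_1\le\dots\le a_{n-1}$. Then theorem 4.1 applies with $w_k=d\,a_{n-k+1}$, and the bound for $g^*$ is attained. In particular, for $X=\mathbf P^r$, the bound for $g^*$ in theorem 4.2 is attained with $s_k=a_1\cdots a_{r-k}$.*

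*Proof.* Let $f_1,\dots,f_{n-1}$ be the equations. Let $Y$ be a $k$-dimensional variety with $\Gamma\subset Y\subset X$. By Krull's theorem, the components through $\Gamma$ of $Y\cap\{f_1=\dots=f_{n-k+l}=0\}$ have dimension at most $k-l$.

For $l=1,\dots,k-1$, choose a general form of degree $a_{n-k+l}$ in the ideal $(f_1,\dots,f_{n-k+l})$. Cutting $Y$ successively with these forms lowers the dimension of all components through $\Gamma$ at each step. So $\Gamma$ is a component of the final intersection, and Bézout's theorem gives
$$d\le a_{n-k+1}\cdots a_{n-1}\deg Y .$$
Hence $\Pi(Y)\le d^k/\deg Y\le w_2\cdots w_k$. Finally $g^*=p_a(\Gamma)$, and equality is the adjunction formula. ◇

**Example 4.4.** Let $\Gamma\subset\mathbf P^r$, $r\ge3$, be non-degenerate and lie on no surface of degree $<s$. We may take $s_k=r-k+1$ for $k\ge3$. We find, for all $d$ and $s$,
$$2g-2\le d\Big(\frac ds+\frac s{r-2}+\sum_{i=1}^{r-3}\frac1i-4\Big).$$
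For $r=3$ this is Halphen's inequality. In general, the terms $d^2/s$ and $ds/(r-2)$ are the main terms of the bound proved in [CCD1] for $d\gg s$.

**Remark 4.5.** When the ratios $s_k/s_{k+1}$ are not integers, the bounds of [GP] and [CCD3] contain correction terms, in their ranges of validity, which our method does not recover. We also leave two questions open. One is whether theorem 4.2 holds for the arithmetic genus of non-Gorenstein curves. The other is whether only complete intersections attain it.

## 5. Applications to linear series.

In this section $\Gamma\subset\mathbf P^r$ is an integral curve, and $H$ is the hyperplane class. We fix real numbers $1\le a_1\le\dots\le a_{r-1}$ with product $d$, such that $\Gamma$ satisfies the flag condition with $s_k=a_1\cdots a_{r-k}$. Put $s=a_1$, so that $\Gamma$ lies on no hypersurface of degree $<s$. Define $G$ by
$$2G-2=d(a_1+\dots+a_{r-1}-r-1).$$
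Theorem 4.2 says that $g\le G$.

A base point free $g^N_\delta$ on $C$, not necessarily complete, is *cut out in degree $e$* if it is the moving part of the series cut by a linear system of hypersurfaces of degree $e$.

**Theorem 5.1.** *Consider a base point free $g^N_\delta$ on $C$, with $N\ge1$, and an integer $m$ with $\delta\le md$. If $N\ge2$, assume $3(m-1)<s$. Then either the series is cut out in some degree $<m$, or*
$$g\le G+2\delta-\frac{s\,(md-\delta)^2}{4m^2d}.\tag{5}$$

*Proof.* Assume first that $N=1$, and that the pencil is not cut out in degree $<m$. Put
$$u=\frac\delta d,\qquad\rho=1-\frac12\Big(1-\frac um\Big)^2\ge\frac12 .$$
Then (5) reads $2g\le2G+4\delta-sd(1-\rho)$. If $s\le8u$, this follows from $g\le G$. So assume $s>8u$.

We apply theorem 4.1 to the image $\Gamma'$ of $C$ in $X=\mathbf P^r\times\mathbf P^1$. Let $F$ be the class of a fibre over $\mathbf P^1$. For a $k$-dimensional variety $Y\supset\Gamma'$, put $q=H^k\cdot Y$ and $p=H^{k-1}\cdot F\cdot Y$. The ample classes $H+(\kappa/k)F$ give
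$$\Pi(Y)\le d^k\inf_{\kappa>0}\frac{\exp(\kappa u)}{q+\kappa p}.\tag{6}$$
We claim that $\Pi(Y)\le\Pi_k$, where
$$\Pi_k=d^k/s_k\quad(1\le k<r),\qquad\Pi_r=\rho\,d^r,\qquad\Pi_{r+1}=3u\,d^{r+1}.$$
There are three cases.

(i) Case $q=0$. Then $Y$ is the product of $\mathbf P^1$ with a variety through $\Gamma$, of dimension $k-1$ and degree $p\ge s_{k-1}$. Taking $\kappa=1/u$ gives $\Pi(Y)\le3u\,d^k/s_{k-1}$. This is the claim for $k=r+1$. For $k\le r$ we have $s_{k-1}\ge s\,s_k>8u\,s_k$, so $\Pi(Y)\le d^k/(2s_k)\le\Pi_k$.

(ii) Case $q>0$, with $k<r$ or $q\ge2$. Letting $\kappa\to0$ gives $\Pi(Y)\le d^k/q$. This suffices, since $q\ge s_k$ and $\rho\ge1/2$.

(iii) Case $k=r$ and $q=1$. Then $Y$ has an equation $y_0P_1=y_1P_0$, where $P_0,P_1$ are forms of degree $p$ on $\mathbf P^r$. If both vanish on $\Gamma$, then $p\ge s>8u$, and $\kappa=1/u$ gives $\Pi(Y)\le d^r/2$. Otherwise they cut out the pencil, so $p\ge m$. Put $x=1-u/m$ and let $\kappa$ tend to $x/u$ in (6). We get
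$$\Pi(Y)\le d^r(1-x)\exp(x)\le d^r(1-x^2/2)=\Pi_r .$$

This proves the claim. Take $w_k=\Pi_k/\Pi_{k-1}$. Then $w_k=d\,a_{r-k+1}$ for $2\le k<r$, while $w_r=\rho sd$ and $w_{r+1}=3\delta/\rho\le6\delta$. Since $K_X\cdot\Gamma'=-(r+1)d-2\delta$, theorem 4.1 gives (5).

Now let $N\ge2$, and suppose that (5) fails. Dividing by one section, identify the series with an $(N+1)$-dimensional space $V\subset\mathbf C(\Gamma)$ containing $1$. Each non-constant $f\in V$ has degree at most $\delta$. The right side of (5) increases with $\delta$ for $\delta\le md$. So, by the case $N=1$, each $f\in V$ is the restriction of a quotient $\tilde f=P/Q$ of forms of the same degree $<m$, with $Q|_\Gamma\ne0$.

No non-zero form of degree $\le3(m-1)$ vanishes on $\Gamma$. Clearing denominators, we see that the rational function $\tilde f$ is determined by $f$ and depends linearly on it. Let $Q_0$ be the least common multiple of the reduced denominators of all the $\tilde f$. It is the reduced denominator of a general $\tilde f$. Hence $\deg Q_0<m$ and $Q_0|_\Gamma\ne0$. The forms $Q_0\tilde f$ cut out the series. ◇

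As in [CC], a series contained in $|D|$ is *primary* if $h^0\mathcal O_C(D-H)=0$.

**Corollary 5.2.** *Let $m\ge1$ be an integer with $3(m-1)<s$. Consider a $g^N_\delta$ on $C$. Assume either that $N\ge\binom{m+r-1}{r}$, or that the series is primary and $N\ge\binom{m+r-2}{r-1}$. Then*
$$\delta\ge md\left(1-2\sqrt{\frac{G-g+2md}{sd}}\right).$$

*Proof.* We may remove the base points and assume $\delta\le md$. The inequality follows from (5). So it is enough to exclude that the series is cut out by an $(N+1)$-dimensional space of forms of degree $e<m$.

In the first case there are too few forms of degree $e$. In the second case, restriction to a general hyperplane cannot be injective on this space. So some non-zero member is divisible by the equation of the hyperplane. The hyperplane misses the fixed divisor of the space on $C$. Hence $h^0\mathcal O_C(D-H)>0$, a contradiction. ◇

For $m=1$ the corollary bounds the gonality of $C$. It is asymptotically sharp, as the following example shows.

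**Example 5.3.** For $m<s$, the hypersurfaces of degree $m$ cut a series of degree $md$ and dimension $\binom{m+r}r-1$. Consider any sequence of curves with $G-g=o(sd)$, and let $m=o(s)$. Then, for
$$\binom{m+r-1}r\le N<\binom{m+r}r,$$
the least degree of a $g^N_\delta$ is $(1-o(1))\,md$.

The hypothesis $G-g=o(sd)$ cannot be weakened. Let the $a_i$ be integers, and let $0<\mu<s$. Take a general complete intersection of type $(a_1,\dots,a_{r-1})$ whose first hypersurface has multiplicity $\mu$ along a linear space $\Lambda$ of codimension $2$. It has $d/s$ ordinary planar $\mu$-fold points on $\Lambda$. Projection from $\Lambda$ gives a pencil of degree $\delta=d-\mu d/s$, and
$$G-g=\frac ds\binom\mu2<\frac{s\,(d-\delta)^2}{2d}.$$
Taking $\mu$ proportional to $s$, with $s$ large, also shows that the coefficient $1/4$ in (5) cannot be replaced by a constant larger than $1/2$.
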